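\documentclass{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{thmm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}{Conjecture}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\diag}{diag}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}

\begin{document}

\title{Strongly regular graphs are split by logarithmically many vertices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that in a strongly regular graph on $v$ vertices, apart from three families and their complements, one can individualize $O(\log v)$ vertices so that the $3$-dimensional Weisfeiler--Leman algorithm gives every vertex its own colour. Hence these graphs have at most $v^{O(\log v)}$ automorphisms. This is a best possible form of a conjecture of Babai.

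It also follows that all strongly regular graphs have Weisfeiler--Leman dimension $O(\log v)$, and that their isomorphism can be tested in time $v^{O(\log v)}$.
\end{abstract}

\maketitle

\setcounter{section}{-1}
\section{Introduction}

Let $G$ be a \textit{strongly regular} graph with parameters $(v,k,\lambda,\mu)$. So $G$ has $v$ vertices, all of degree $k$, and two distinct vertices have $\lambda$ or $\mu$ common neighbours according as they are adjacent or not. It is \textit{primitive} unless it is a disjoint union of cliques or the complement of one. It is \textit{graphic} if it or its complement is the line graph of some $K_n$ or $K_{n,n}$.

Imprimitive and graphic graphs have $\exp(\Omega(\sqrt v))$ automorphisms. Babai~\cite{Ba2} conjectured that all others have far fewer.

\begin{conj}[Babai]\label{conj}
A primitive, non-graphic strongly regular graph has at most $\exp((\log v)^{O(1)})$ automorphisms.
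\end{conj}

The combinatorial approach to this conjecture, and to isomorphism testing, is to name a few vertices and to identify the others by counting. Let $S$ be a set of vertices. We say that a set of vertices is \textit{definable from $S$} if it is defined in $G$ by a first order formula with counting quantifiers $\exists^{\ge i}$, which uses the elements of $S$ as constants and at most four variables. Variables may be reused and the formula may have any length. Equivalently~\cite{CFI}, the set is a union of colour classes of the $3$-dimensional Weisfeiler--Leman algorithm, run after the elements of $S$ have been given individual colours. We say that $S$ \textit{splits} $G$ if every vertex is definable from $S$. Let $\sigma(G)$ be the least size of such a set.

Our main result is this.

\begin{thmm}\label{th:main}
There is a constant $C$ such that $\sigma(G)\le C\log v$ for every primitive, non-graphic strongly regular graph $G$.
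\end{thmm}

It has three consequences.

\begin{thmm}\label{th:cons}
Let $G$ be a strongly regular graph on $v$ vertices.
\begin{itemize}
\item[(i)] If $G$ is primitive and non-graphic, then $|\Aut(G)|\le v^{C\log v}$.
\item[(ii)] The $O(\log v)$-dimensional Weisfeiler--Leman algorithm distinguishes $G$ from every graph not isomorphic to it.
\item[(iii)] A canonical form of $G$ can be computed in time $v^{O(\log v)}$.
\end{itemize}
\end{thmm}

The Latin square graph of the group $\mathbb Z_2^t$ has $4^t$ vertices and admits $GL(t,2)$. So Theorem~\ref{th:main} and Theorem~\ref{th:cons}(i) are sharp up to the value of $C$. We argue by contradiction and obtain no explicit value.

The earlier general bounds for splitting were powers of $v$. Babai~\cite{Ba1} showed that $O(\sqrt v\log v)$ vertices suffice, and Spielman~\cite{Sp} lowered the exponent to $1/3$. Chen, Sun and Teng proved that $|\Aut(G)|\le\exp(v^{9/37+o(1)})$ in the situation of Conjecture~\ref{conj} (see~\cite{Ba2}, \cite{SW}). Babai, Chen, Sun, Teng and Wilmes~\cite{BCSTW} tested isomorphism in time $\exp(v^{1/5+o(1)})$. These works give better bounds in restricted ranges of the parameters. Logarithmic bounds were known for Latin squares~\cite{Mi} and Steiner systems~\cite{BW1}, \cite{CST}.

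More is known by way of group theory. Babai~\cite{Ba2} proved Conjecture~\ref{conj} when $\Aut(G)$ is primitive, and we understand that Pyber has obtained a quasipolynomial bound on $|\Aut(G)|$ in general (unpublished, cf.~\cite{Ba4}). Babai's isomorphism test for arbitrary graphs~\cite{Ba3} runs in time $\exp(O(\log^3v))$ according to~\cite{He}. These results do not bound $\sigma(G)$ or the Weisfeiler--Leman dimension. Our proof uses no group theory.

Our starting point is Pyber's theorem~\cite{Py}, which grew out of~\cite{Sp}, that strongly regular graphs outside three families are highly pseudo-random. We show that such graphs contain pseudo-random \emph{definable sets}: random sets, definable from few vertices, which contain any two given vertices almost independently. Neighbourhoods of random vertices have this property when $\lambda$ is close to $\mu$. The main difficulty is the case when $\lambda$ is much larger than $\mu$.

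Starting from a vertex $u$, we then alternately take the neighbourhood and intersect with one of these sets. After logarithmically many steps the size of the resulting set can be steered to a small constant times $v/k$. Its neighbourhood then has constant density and tells $u$ from any other vertex. The use of pairwise independence over logarithmically many rounds comes from~\cite{BW1} and~\cite{CST}. The steering was suggested by the barely rigid extensions of Shelah and Spencer~\cite{SS}.

\section{General bounds}

Throughout, $G$ is primitive, with vertex set $V$, adjacency matrix $A$ and eigenvalues $k>r>0>-m$. We write $J$ for the all-ones matrix and set
$$q=v/k,\qquad \Lambda=\max\{r,m\}.$$
For $X,Y\subseteq V$ let $N(X)$ be the set of vertices with a neighbour in $X$, let $d(u,X)=|N(u)\cap X|$, and let $e(X,Y)=1_X^TA1_Y$. The following facts are standard, see~\cite{BV}.

\begin{prop}\label{pr:basic}
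We have
\begin{itemize}
\item[(i)] $A^2=(k-\mu)I+(\lambda-\mu)A+\mu J$ and $k(k-1-\lambda)=\mu(v-k-1)$,
\item[(ii)] $r-m=\lambda-\mu$, $rm=k-\mu$ and $(k-r)(k+m)=\mu v$,
\item[(iii)] $m$ is an integer unless $v=2k+1$,
\item[(iv)] $e(X,X)\le |X|^2/q+r|X|$ for all $X\subseteq V$,
\item[(v)] a clique has at most $1+k/m$ vertices, and in the case of equality every other vertex has exactly $\mu/m$ neighbours in it.
\end{itemize}
\end{prop}

We also need a consequence of Seidel's absolute bound~\cite[Lemma 1.3]{Py}.

\begin{lem}[Pyber]\label{lem:py}
Every primitive strongly regular graph satisfies $\Lambda^4<vk^2$.
\end{lem}

Dense graphs are covered by the argument of~\cite{Ba1}.

\begin{lem}[Babai]\label{lem:dense}
If $k<v/2$, then $\sigma(G)=O(q\log v)$.
\end{lem}

\begin{proof}
For $u\ne u'$ the size of $N(u)\triangle N(u')$ depends only on whether $u$ and $u'$ are adjacent. Both $G$ and its complement have diameter two, so by the triangle inequality each of the two values is at most twice the other. The average over all pairs is $2k(v-k)/(v-1)\ge k$. Hence both values are at least $k/2$, and with positive probability $\lceil 4q\log v\rceil$ random vertices meet all these sets.
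\end{proof}

Suppose now that Theorem~\ref{th:main} is false. Then there is a sequence of primitive, non-graphic strongly regular graphs with $\sigma(G)/\log v\to\infty$. We fix such a sequence. All asymptotic notation refers to it, and we pass to subsequences without comment. We will reach a contradiction by proving that $\sigma(G)=O(\log v)$.

Complementation does not change $\sigma(G)$, so we assume that $k<v/2$. By Lemma~\ref{lem:dense} we have $q\to\infty$. In particular $m$ is an integer.

\section{Geometric vs non-geometric graphs}

We first dispose of graphs with very large $\lambda$, using two known results. The first is an asymptotic form, stated in~\cite{BW2}, of a theorem of Metsch~\cite{Me}. The second is from~\cite{BW1} and~\cite{CST}.

\begin{thm}[Metsch; Babai, Wilmes]\label{th:metsch}
If $k\mu=o(\lambda^2)$, then every edge lies in a unique maximal clique of size $(1+o(1))\lambda$, and all other maximal cliques have size $o(\lambda)$.
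\end{thm}

\begin{thm}[Babai, Wilmes; Chen, Sun, Teng]\label{th:steiner}
In a Steiner system $S(2,m,n)$ with $3\le m<n$ one can individualize $O(\log n)$ points and blocks so that colour refinement on the incidence graph gives all points and blocks distinct colours.
\end{thm}

The first half of the next proof is a variant of Neumaier's claw bound~\cite{Ne}. An explicit bound of this strength is due to Koolen, Lv, Markowsky and Park~\cite{KLMP}.

\begin{lem}\label{lem:geom}
If $k\mu=o(\lambda^2)$, then $\sigma(G)=O(\log v)$.
\end{lem}

\begin{proof}
Proposition~\ref{pr:basic}(ii) gives $r\sim\lambda$ and $m\sim k/\lambda$, so $m\mu=o(\lambda)$. Call the large cliques of Theorem~\ref{th:metsch} lines. There are $(1+o(1))vk/\lambda^2=o(v)$ of them. Call a line full if it has $\kappa=1+k/m$ vertices. By Proposition~\ref{pr:basic}(v), a vertex $u$ lies on $t(u)\ge m$ lines, with equality if and only if all of them are full.

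Let $U=\{u:t(u)>m\}$. If $M$ is the vertex-line incidence matrix, then $MM^T=(A+mI)+\diag(t(u)-m)$ is positive definite on $U$. So $|U|$ is at most the number of lines. In particular a full line exists, and $\alpha=\mu/m$ is a positive integer.

For $u\in U$ the numbers $\kappa-|\ell|$ over the lines $\ell$ through $u$ add up to at least $k/m\sim\lambda$, and each is $o(\lambda)$. So $u$ is on at least three lines which are not full. These lie in $U$, whence $d(u,U)\ge2\lambda$. But by Proposition~\ref{pr:basic}(iv) the average degree in $U$ is at most $r+O(m^2)\sim\lambda$, since $m^2\le m\mu$. Therefore $U$ is empty. Thus $G$ is the point graph of a partial geometry with $\kappa$ points on a line, $m$ lines through a point, and nexus $\alpha\le m$.

Suppose that $\alpha\le m-2$. The intersection graph of the lines is then a primitive strongly regular graph with $m(1+(\kappa-1)(m-1)/\alpha)$ vertices, degree $\kappa(m-1)$ and least eigenvalue $-\kappa$. Its Krein condition reads $(m-2\alpha)(\kappa-1)\le(m-2)(m-\alpha)^2$, see~\cite{BV}. If $\alpha\le m/3$, this gives $\kappa=O(m^2)$. If $\alpha>m/3$, then Lemma~\ref{lem:py} gives $\kappa^4<3\kappa m(\kappa m)^2$. In both cases $\kappa=O(m^2\alpha)=O(m\mu)=o(\lambda)$, which is false.

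So the geometry is the dual of a Steiner system ($\alpha=m$) or a net ($\alpha=m-1$). As $G$ is non-graphic, $m\ge3$. A triangle lies in a line if and only if its vertices have at least $\lambda/2$ common neighbours. Representing a line by any of its edges, we can therefore simulate colour refinement on the incidence graph with four variables. If $\alpha=m$ we are done by Theorem~\ref{th:steiner}.

For a net we follow Miller~\cite{Mi}. Four vertices suffice to define three concurrent lines, and hence their parallel classes. These make $V$ a Latin square, in which the definable vertices form a subsquare. Naming a vertex outside this subsquare at least doubles its order, so $\log_2\kappa$ more vertices suffice.
\end{proof}

From now on we may assume that $\lambda^2=O(k\mu)$. Set
$$\beta=\max\{\lambda,\mu\}/k,\qquad a=\log v/\log q,\qquad P=A/k,\qquad Q=P-J/v.$$
We may also assume that $a$ is bounded or tends to infinity. Let $Z_i$ denote the set of common neighbours of $i$ independent, uniformly random vertices.

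\begin{lem}\label{lem:est}
The following estimates hold.
\begin{itemize}
\item[(i)] $\mu=(1+O(\beta))k/q$, $(1-o(1))/q\le\beta=O(q^{-1/2})$, $k\ge(1-o(1))q$, and $\Lambda\le\beta k+\sqrt k=O(kq^{-1/2})$.
\item[(ii)] For $u\neq u'$ we have $(P^2)_{uu'}=O((1+q\beta A_{uu'})/v)$ and $(P^3)_{uu'}=O(1/v)$. For $i\ge4$ all entries of $P^i$ are $O(1/v)$.
\item[(iii)] The absolute values of the entries in a row of $Q^2$ have sum $O(\beta)$.
\item[(iv)] Let $i\le a+1$ and $u\ne u'$. Then $\PP(u\in Z_i)=q^{-i}$. The quantity $q^{2i}\PP(u,u'\in Z_i)$ is at most $(q\beta)^i$, and is $1+o(1)$ if $u,u'$ are non-adjacent. If $a\to\infty$, then this quantity and $(q\beta)^i$ are both $1+O(v^{-1/5})$.
\end{itemize}
\end{lem}

\begin{proof}
Proposition~\ref{pr:basic}(i) gives $\mu=O(k/q)$, hence $\beta=O(q^{-1/2})$, and then the formula for $\mu$. The rest of (i) follows from $\mu\ge1$ and Proposition~\ref{pr:basic}(ii).

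The entries of $P^2$ are $1/k$, $\lambda/k^2$ and $\mu/k^2=(1+O(\beta))/v$. This gives the claim on $P^2$, and also (iii), as $Q^2=P^2-J/v$. The off-diagonal entries of $A^3=(k-\mu)A+(\lambda-\mu)A^2+\mu kJ$ are at most $k+\beta^2k^2+\mu k=O(k^2/q)$. A row of $P^2$ has squared length at most $k^{-2}+\beta^2/k+O(1/v)=O(1/v)$. This bounds the entries of $P^4$, and hence those of all higher powers.

Finally, $q^{2i}\PP(u,u'\in Z_i)$ equals $(\lambda q/k)^i$ or $(\mu q/k)^i$. By Proposition~\ref{pr:basic}(ii) and Lemma~\ref{lem:py}, both $\lambda q/k$ and $\mu q/k$ are $1+O(q\Lambda/k)=1+O(q^{3/2}v^{-1/4})$. Together with (i) this proves (iv).
\end{proof}

\section{Pseudo-random definable sets}

We write $f\lesssim g$ if $f\le q^{o(1)}g$, and $f\approx g$ if $f\lesssim g\lesssim f$. We write $f\ll g$ if $f\le q^{-c}g$ for some constant $c>0$ and all large graphs in our sequence. On a suitable subsequence either $f\ll g$ or $f\gtrsim g$. We use this dichotomy finitely many times. All estimates are uniform in the vertices involved, and inequalities between matrices are meant entrywise.

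A random subset $X$ of $V$ is \textit{uniform of size $n$} if always $|X|\approx n$, and
$$\PP(u\in X)\lesssim n/v,\qquad \PP(u,u'\in X)\lesssim(n/v)^2$$
for all $u\ne u'$. It is \textit{weakly uniform} if the same holds, except that for adjacent $u,u'$ the last bound is relaxed to $q(n/v)^2=n^2/(vk)$. Three simple facts will be used repeatedly.
\begin{itemize}
\item If $n\gg1$, then in either definition the bound for pairs implies the bound for vertices, by summing over $u'$.
\item The bounds survive conditioning on an event of probability $\gtrsim1$.
\item If $\E|X|\gtrsim n$ and $\E|X|^2\lesssim n^2$, then $|X|\approx n$ with probability $\gtrsim1$, by the inequalities of Paley--Zygmund and Markov.
\end{itemize}

We will fix a set $S_0$ of $O(\log v)$ vertices. It is empty except in one case of Proposition~\ref{pr:mid}. A random set is \textit{cheap} if each of its values is definable from $S_0$ and $O(a)$ further vertices. Since $a\log q=\log v$, we can afford $O(\log q)$ cheap sets.

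Choose an integer $j\le a+1$ such that
$$y=vq^{-j}\quad\text{satisfies}\quad 1\lesssim y\ll q,\qquad\text{and put}\quad D=k\beta^j=y(q\beta)^j/q.$$
(Take $1\le y<q$, and increase $j$ by one if $y\approx q$.) Since $k\gtrsim q$, we have $j\ge2$. Note that $\E|Z_j|=y$ and $\E\,e(Z_j,Z_j)\le yD$. When $D\gg y$, adjacent pairs lie in $Z_j$ too often for $Z_j$ to be useful. We treat this case first, with the help of the least eigenvalue.

\begin{lem}\label{lem:psd}
For any $f\in\mathbb R^V$, fewer than $m$ coordinates of $(A+mI)f$ exceed $(2f^T(A+mI)f)^{1/2}$.
\end{lem}

\begin{proof}
If $|W|=m$, then $1_W^T(A+mI)1_W\le2m^2$. Apply the Cauchy--Schwarz inequality to $1_W$ and $f$ for the positive semidefinite form $A+mI$.
\end{proof}

\begin{lem}\label{lem:edge}
If $D\gg y$, then there is a cheap weakly uniform set of size $n$, where $\min\{D,q\beta\}\lesssim n\ll q$.
\end{lem}

\begin{proof}
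We have $(q\beta)^j\gg q$. By Lemma~\ref{lem:est} it follows that $a$ is bounded, $q\beta\gg1$, $\beta=\lambda/k$ and $j\ge3$. So $\mu\approx v/q^2\ge qy$. Also $m\le k/(\lambda-\mu)=O(1/\beta)$. Altogether
$$m\ll q\lesssim\mu\ll\lambda,\qquad v\le q^{O(1)}.$$
Let $\omega$ be a median, over all edges, of the size of the largest clique containing the edge.

\smallskip
\textit{Case 1: $\omega\ll\lambda$.} Call an edge thin if it is in no clique larger than $\omega$. Let $\varepsilon\lambda$ be the largest average degree of the common neighbourhood of a thin edge. We claim that $\varepsilon\ll1$.

Otherwise $\varepsilon\gtrsim1$. Inside such a neighbourhood take an induced subgraph of minimum degree at least $\varepsilon\lambda/2$, and in it a maximum independent set $W$. Non-adjacent vertices have only $\mu\ll\lambda$ common neighbours, so inclusion--exclusion gives $|W|<\lceil4/\varepsilon\rceil\lesssim1$. At most $|W|^2\mu\ll\lambda$ vertices have two neighbours in $W$. Hence some $w\in W$ is the only neighbour in $W$ of $\gtrsim\lambda$ vertices of the subgraph. These form a clique, as $W$ is maximum. This contradicts thinness and proves the claim.

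Choose a uniformly random ordered edge $zz'$, and then independent, uniformly random common neighbours $w_1,w_2,\dots$ of $z$ and $z'$. Set $X_i=N(w_1)\cap\dots\cap N(w_i)$. Each possible tuple $(z,z',w_1,\dots,w_i)$ has probability $1/(vk\lambda^i)$. For $i\ge j$ we have $v^2\mu^i\le vk\lambda^i$, and counting tuples gives
\begin{gather}
\PP(u,u'\in X_i,\ |X_i|\le n)\le
\begin{cases}n^2/(vk)&\text{for adjacent }u,u',\\ n^2/v^2&\text{for other }u\ne u',\end{cases}\label{eq:pair}\\
\PP(|X_j|\le\eta D)\le\eta,\qquad \PP(|X_{i+1}|\le\eta\beta|X_i|)\le4\eta.\label{eq:drop}
\end{gather}
For \eqref{eq:pair}, choose first the $w$'s and then $z,z'$. For the first part of \eqref{eq:drop}, choose $z$, then the $w$'s, then $z'$. For the second part, choose $w_1,\dots,w_i$, then $z\in X_i$, then $w_{i+1}\in N(z)$, then $z'\in X_{i+1}$. This gives at most $\eta\lambda\sum|X_i|^2$ tuples, where the sum is over all $(w_1,\dots,w_i)$ with $|X_i|\ge2$. The sum is at most $2(vk\lambda^i+v^2\mu^i)\le4vk\lambda^i$.

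Suppose that $zz'$ is thin. By Lemma~\ref{lem:psd}, fewer than $m$ vertices are adjacent to more than a fraction $\varphi=(2\varepsilon+2m/\lambda)^{1/2}\ll1$ of its common neighbours. So for a large constant $t\ge j$, the conditional expectation of $|X_t|$ is at most $m+v\varphi^t\le m+1$. Hence $|X_t|\le2m+2$ with probability at least $1/4$. For a small constant $\eta$, with probability at least $1/8$ this holds and none of the events in \eqref{eq:drop} with $j\le i<t$ occurs.

Within this event there is one of probability $\gtrsim1$ on which $n_i\le|X_i|<2n_i$ for fixed numbers $n_j,\dots,n_t$. Then $n_j\gtrsim D$, $n_{i+1}\gtrsim\beta n_i$ and $n_t\ll q$. Condition on it, and take the first $i\ge j$ with $n_i\ll q$. By \eqref{eq:pair}, the set $X_i$ is as required.

\smallskip
\textit{Case 2: $\omega\approx\lambda$.} Now call a maximal clique with at least $\omega$ vertices a line. A vertex outside a line $\ell$ has a non-neighbour in $\ell$, and hence at most $\mu\ll\omega$ neighbours in $\ell$. So $\ell$ is the intersection of the closed neighbourhoods of boundedly many of its vertices, as a random choice shows. Also, two lines share at most $\mu$ vertices, so by inclusion--exclusion an edge lies in $\lesssim1$ lines.

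Every edge of $\ell$ has exactly $L(\ell)=\lambda+2-|\ell|$ common neighbours outside $\ell$. We have $\sum_{w\notin\ell}d(w,\ell)\approx\lambda k\gg v$. By convexity $|\ell|^2L(\ell)\gtrsim(\lambda k)^2/v$, that is, $L(\ell)\gtrsim\mu$. The lines cover at least half of the edges. So there are a number $L\gtrsim\mu$ and a family $\mathcal L$ of $\gtrsim vk/\lambda^2$ lines with $L\le L(\ell)<2L$.

We claim that
\begin{equation}\label{eq:dich}
L/k+q/\lambda\gtrsim\beta.
\end{equation}
This is clear if $L\gtrsim\lambda$. If $L\ll\lambda$, then no two lines of $\mathcal L$ share an edge, so two of them meet in at most one vertex. On average a vertex lies on at least $|\mathcal L|\omega/v\gg1$ of them. Counting intersecting pairs gives $v(|\mathcal L|\omega/v)^2\le2|\mathcal L|^2$. Thus $\lambda^2\lesssim v$, which is $q/\lambda\gtrsim\beta$.

Choose uniformly at random a line $\ell\in\mathcal L$ and an ordered edge $zz'$ of $\ell$. Then choose independent, uniformly random common neighbours $w_1,\dots,w_t$ of $z$ and $z'$ outside $\ell$. Here $t$ is a constant with $v(\mu/\lambda+\sqrt{m/q})^{t}\ll1$. Set $X_i=\ell\cap N(w_1)\cap\dots\cap N(w_i)$. The edge $zz'$ equals any given edge with probability $\lesssim1/(vk)$. Given $\ell,w_1,\dots,w_i$, it is uniform among the ordered edges of the clique $X_i$. So \eqref{eq:pair} holds again, with $\lesssim$ in place of $\le$.

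Choose $b\ge2$ such that $b\le d(w_1,\ell)<2b$ with probability $\gtrsim1$. By Jensen's inequality the same holds for all $w_i$ simultaneously with probability $\gtrsim1$. Within this event choose an event $\mathcal E$ of probability $\gtrsim1$ on which $n_i\le|X_i|<2n_i$ for fixed numbers $n_0,\dots,n_t$. Thus $n_0\approx\lambda$ and $n_1\approx b$. We claim that
\begin{equation}\label{eq:two}
(L/k+b/\lambda)\,n_i\lesssim n_{i+1}\lesssim\bigl(\mu/\lambda+\sqrt{m/n_i}\bigr)n_i.
\end{equation}

Given $\ell,w_1,\dots,w_i$ and $z$, a neighbour $w\notin\ell$ of $z$ is chosen as $w_{i+1}$ with probability at most $2d(w,X_i)/(L|X_i|)$. The number of such neighbours with $d(w,\ell)\ge b$ is at most $\min\{k,2L|\ell|/(b-1)\}$. Hence $\PP(\mathcal E)\lesssim\min\{k/L,\lambda/b\}\,n_{i+1}/n_i$, which gives the lower bound.

For the upper bound apply Lemma~\ref{lem:psd} to $f=1_{X_i}-(|X_i|/|\ell|)1_\ell$. It is supported on a clique and has sum zero, so $f^T(A+mI)f\le m|X_i|$. Therefore
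$$|X_{i+1}|\le\mu|X_i|/\omega+\sqrt{2m|X_i|}$$
except with probability at most $m/L\ll1$. In particular this holds somewhere in $\mathcal E$, and \eqref{eq:two} follows.

By the upper bound in \eqref{eq:two} and the choice of $t$, there is a first $i\ge1$ with $n_i\ll q$. If $i=1$, then $n_1\gtrsim\lambda L/k\gtrsim q\beta$. Otherwise $b\gtrsim q$ and $n_{i-1}\gtrsim q$, so $n_i\gtrsim q\beta$ by \eqref{eq:dich} and \eqref{eq:two}. Conditioned on $\mathcal E$, the set $X_i$ is as required.
\end{proof}

\begin{prop}\label{pr:mid}
For a suitable $S_0$ there is a cheap weakly uniform set of size $n$, where $1\ll n\ll q$ and $n\gtrsim q\beta$.
\end{prop}

\begin{proof}
If $D\lesssim y$, then $(q\beta)^j\lesssim q$ and $\E|Z_j|^2\lesssim y^2$. Conditioning $Z_j$ on its size then gives a cheap weakly uniform set of size $y$. If $D\gg y$ we use Lemma~\ref{lem:edge}. In both cases we get a cheap weakly uniform set of size $n_0$, where $\min\{y+D,q\beta\}\lesssim n_0\ll q$.

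We are done unless $n_0\ll q\beta$ or $n_0\approx q\beta\approx1$. In the latter case $(q\beta)^j\approx1$, $D\ll y$ and $n_0=y$. So in both remaining cases
\begin{equation}\label{eq:rest}
1\lesssim y+D\lesssim n_0\ll\sqrt q,\qquad \Gamma:=(q\beta)^{j-1}=D/(\beta y)\ll q.
\end{equation}

Let $Z=Z_{j-1}$, which contains each vertex with probability $y/k$. For a fixed non-empty set $X$ let $\xi=|N(X)\cap Z|$ and $M=\E\xi$. We have $\sum_ud(u,X)=k|X|$ and
\begin{equation}\label{eq:sq}
\sum_ud(u,X)^2\le k|X|(1+\beta|X|).
\end{equation}
From this, Proposition~\ref{pr:basic}(iv) for $N(X)$, and Lemma~\ref{lem:est}(iv) we get
\begin{equation}\label{eq:mom}
\frac{y|X|}{1+\beta|X|}\le M\le y|X|,\qquad \E\xi^2\le(1+o(1))M^2+O(M(1+D)).
\end{equation}
Indeed, adjacent pairs contribute at most $\Gamma M^2/q+\Lambda\beta^{j-1}M$ to $\E\xi^2$, and $\Lambda\beta^{j-1}\le D+\sqrt D$ since $j\ge2$. In particular, if $M\gg1+D$, then $\xi\sim M$ with probability $1-o(1)$.

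\smallskip
\textit{The starting set.} If $y\gg1$, let $X_0$ be the random set found above, and let $x_0=n_0$. Here $n_0\ll q\beta$.

If $y\approx1$, we construct a fixed set $X_0$ of size $x_0\approx\sqrt q$. Suppose first that $y<1/2$. Start with $X=V$. As long as $|X|>\sqrt q$ we have $M\gtrsim\sqrt q$, and we replace $X$ by a value of $N(X)\cap Z$ of size $(1+o(1))M$. After one step $|X|\le q$, and every step reduces $|X|$ by at least a quarter.

Suppose next that $y\ge1/2$. Start with a single vertex. As long as $|X|<\min\{\sqrt q,1/\beta\}$, intersect $N(X)$ with the union of $40$ independent copies of $Z$. The size of the result has mean at least $32M\ge8|X|$ and second moment $O(M(M+1+D))$. So it takes a value between $2|X|$ and $O(M+1+D)$, and we replace $X$ by such a set.

Either process stops after $O(\log q)$ steps at a set $X_0$ of size $\approx\sqrt q$. We let $S_0$ consist of the $O(a\log q)=O(\log v)$ vertices used.

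\smallskip
\textit{Random steps.} For $i<t$ let $X_{i+1}=N(X_i)\cap Z$, with an independent copy of $Z$ each time, and put $x_i=x_0y^i$. If $y\gg1$, let $t$ be least with $x_t\gtrsim q\beta$. Then $x_t\ll q\beta y\ll q$. If $y\approx1$, let $t$ be a large constant. In both cases $x_t$ is in the required range, and $x_i\lesssim1/\beta$ and $x_{i+1}\gg1+D$ for $i<t$.

By \eqref{eq:mom}, with probability $1-o(1)$ each $|X_{i+1}|$ is within a factor $2$ of its conditional mean, and so $|X_i|\approx x_i$ for all $i$. If this fails at some step, we replace the set by the empty set. It remains to bound the probabilities of pairs.

Let $\nu_i(u)=\PP(u\in X_i)/x_i$. Let $K_i$ be the matrix with zero diagonal and other entries $\PP(u,u'\in X_i)/x_i^2$. By the \textit{mass} of a vector or matrix we mean the sum of its entries. Both $\nu_i$ and $K_i$ have mass $\lesssim1$. Writing $\circ$ for the entrywise product, define
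$$T_0(K)=(PKP)\circ(J-I),\qquad T_1(K)=\Gamma\,(PKP)\circ A,\qquad T=T_0+T_1.$$
Every element of $X_{i+1}$ has a neighbour in $X_i$, so
$$\nu_{i+1}\le P\nu_i,\qquad K_{i+1}\lesssim T\bigl(K_i+\diag(\nu_i)/x_i\bigr).$$
We must show that $K_t\lesssim U:=(J-I)/v^2+A/(vk)$. By Lemma~\ref{lem:est}(ii) and \eqref{eq:rest} we have $T(U)\lesssim U$. Since $\beta\Gamma=D/y\lesssim x_i$, we also have $T(I/(vx_i))\lesssim U$. If $y\gg1$, then $\nu_0\lesssim1/v$ and $K_0\lesssim U$, so we are done by induction.

If $y\approx1$, then $\nu_i\lesssim1/v$ for $i\ge4$ by Lemma~\ref{lem:est}(ii), and hence $K_t\lesssim T^{t-4}(K_4)+U$. On non-negative matrices with zero diagonal, $T_0$ does not increase the mass, and $T_1$ multiplies it by $O(\Gamma/q)\ll1$, by the bound on $P^3$. Expand $T^{t-4}$ as a sum of words in $T_0$ and $T_1$.

Four consecutive letters $T_0$ turn a matrix of mass $\lesssim1$ into one which is $\lesssim U$, and later letters preserve this. A word without such a run has at least $\lfloor t/4\rfloor-1$ letters $T_1$. For large $t$, the mass before its last letter is then at most $q^{-4}$. So its contribution has entries at most $(1+\Gamma)q^{-4}/k^2\le v^{-2}$. This proves that $K_t\lesssim U$.
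\end{proof}

Passing to neighbourhoods removes the bias towards adjacent pairs.

\begin{cor}\label{co:dense}
There is a cheap uniform set $H$ of size $\delta v$, where $1/q\ll\delta\ll1$.
\end{cor}

\begin{proof}
Let $X$ and $n$ be given by Proposition~\ref{pr:mid}. By \eqref{eq:sq}, the vertices with $d(u,X)\le2(1+\beta|X|)$ account for at least half of $\sum_ud(u,X)$. So for some power of two $h\lesssim1+\beta n$, the set $H=\{u:h\le d(u,X)<2h\}$ has size $\approx kn/h$. Condition on the most likely value of $h$ and put $\delta=n/(qh)$. Then $1/q\ll\min\{n,1/\beta\}/q\lesssim\delta\ll1$.

We have $\E\,d(u,X)\lesssim n/q$. For $u\ne u'$, Lemma~\ref{lem:est}(ii) and $n\gtrsim q\beta$ give
$$\E\,d(u,X)d(u',X)\lesssim\beta k\,\frac nv+k^2\frac{n^2}{v^2}+(A^3)_{uu'}\frac{n^2}{vk}\lesssim\frac{n^2}{q^2}.$$
Markov's inequality shows that $H$ is uniform.
\end{proof}

So far sizes are known only up to factors $q^{o(1)}$. The next lemma controls a product of sizes up to a factor $2$.

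\begin{lem}\label{lem:steer}
There are a constant $\gamma>0$, an integer $t=O(\log q)$, numbers $x_0=1,x_1,\dots,x_t$, and cheap uniform sets $B_1,\dots,B_t$ with boundedly many different distributions, such that $t\ge2$ and
$$q^\gamma\le x_i\le q^{1-\gamma}\ \ (0<i<t),\qquad \frac q{20}\le x_t\le\frac q{10},\qquad |B_i|=\bigl(1+O(\log^{-2}q)\bigr)\frac{qx_i}{x_{i-1}}.$$
\end{lem}

\begin{proof}
Say that a random set has \textit{rate} $f$ if its size is always $(1+O(\log^{-2}q))fq$. Any uniform set acquires a rate after conditioning on an event of probability $\gtrsim1$.

If $a$ is bounded, let $Z=V$. Otherwise let $Z=Z_i$, where $q^3\le vq^{-i}<q^4$. In both cases $n=\E|Z|$ satisfies $q^2\lesssim n\le q^{O(1)}$. Intersect $Z$ with a bounded number $l$ of independent copies of $H$. By convexity the expected size is $\gtrsim n\delta^l$. Vertices lie in this set with probability $\lesssim n\delta^l/v$, and pairs with probability $\lesssim(n\delta^l/v)^2$. So as long as $n\delta^l\gtrsim1$, conditioning gives a cheap uniform set of some rate $f_l\approx n\delta^l/q$.

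Let $g$ be the last of these rates with $g\gg1$. Then $g\lesssim1/\delta\ll q$. Let $l$ be least with $f_l<1/2$. These rates exist because $1/q\ll\delta\ll1$. Put
$$f=f_l<1/2,\qquad F=4f_{l-1}\ge2,\qquad \rho=F/f.$$
Then $4\le\rho\approx1/\delta\ll q$. Two independent copies of a uniform set of size $s\ll v$ have expected intersection $\ll s$. Taking unions and conditioning, we therefore get cheap uniform sets with each of the rates $f,2f,F,2F$.

We choose each ratio $x_i/x_{i-1}$ among $g,f,2f,F,2F$, and take the first and the last to be $g$. So we must get from $x_1=g$ to the interval $[x^*/2,x^*]$, where $x^*=q/(10g)$. Since $1\ll x^*\ll q$ and $4\le\rho\ll q$, this interval lies in an interval $I=[x_-,\rho x_-)$ with $1\ll x_-$ and $\rho x_-\ll q$. Repeated multiplication by $f$ or by $F$ takes $x_1$ to some $x'\in I$ in $O(\log q)$ steps.

For $x\in I$ and $c\in\{1,2\}$, one of $cfx$ and $cFx$ lies in $I$. Make $p=\lceil\log_2\rho\rceil$ such steps, $h$ of them with $c=2$. We arrive at the element of $I$ which equals $2^hf^px'$ up to a power of $\rho$. For some $h$ between $0$ and $p$ it lies in $[x^*/2,x^*]$.
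\end{proof}

\section{Separating vertices}

We begin with a mixing lemma for random sets. It applies to sets far smaller than those covered by the usual eigenvalue bound.

\begin{lem}\label{lem:mix}
Let $B$ be uniform of size $n\gg1$, and let $x\ge1$ with $xn\gg q$. Let $X$ be a random set, independent of $B$, such that for all $u\ne u'$
\begin{equation}\label{eq:dom}
\PP(u\in X)\lesssim x/v,\qquad \PP(u,u'\in X)\lesssim(1+q\beta A_{uu'})(x/v)^2.
\end{equation}
Then $\E\bigl(e(X,B)-|X||B|/q\bigr)^2\ll(xn/q)^2$.
\end{lem}

\begin{proof}
The matrices $K=\E1_X1_X^T/x^2$ and $K'=\E1_B1_B^T/n^2$ are positive semidefinite. The expectation in question is $(kxn)^2\Tr(KQK'Q)$, so we must show that the trace is $\ll v^{-2}$. Write $K=R+\Delta$ and $K'=R'+\Delta'$, where $\Delta$ and $\Delta'$ are the diagonal parts. Since $\Tr(\Delta Q\Delta'Q)\ge0$, we have
$$\Tr(KQK'Q)\le\Tr(RQR'Q)+\|\Delta\|\Tr(K'Q^2)+\|\Delta'\|\Tr(KQ^2).$$
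As $q\beta^2=O(1)$, both $R$ and $R'$ have Frobenius norm $\lesssim1/v$. Also $\|Q\|^2=O(1/q)$, so the first term is $\lesssim q^{-1}v^{-2}$. By Lemma~\ref{lem:est}(iii) the other two terms are
$$\lesssim\frac1{vx}\Bigl(\frac\beta v+\frac1{nk}\Bigr)+\frac1{vn}\Bigl(\frac{\beta+q\beta^2}v+\frac1{xk}\Bigr)\lesssim\frac1{v^2}\Bigl(\beta+\frac1n+\frac q{xn}\Bigr)\ll\frac1{v^2}.\qedhere$$
\end{proof}

We say that $S$ \textit{separates} two vertices if some set definable from $S$ contains exactly one of them. A vertex separated from all others is definable.

\begin{prop}\label{pr:sep}
There are a constant $c>0$, a set $V_0$ of $(1-o(1))v$ vertices, and a random set $S$ of $O(\log v)$ vertices with the following property. For all $u\in V_0$ and $u'\in V\setminus\{u\}$, the set $S$ separates $u$ and $u'$ with probability at least $1-q^{-c}$.
\end{prop}

\begin{proof}
Take $B_1,\dots,B_t$ from Lemma~\ref{lem:steer}, independently. Let $S$ consist of $S_0$, the $O(at)$ vertices needed to define the $B_i$, and $\lceil30\log q\rceil$ further independent, uniformly random vertices. For each $u$ let $u'$ be the vertex least likely to be separated from it. Choose $u$ uniformly at random. By Markov's inequality it suffices to show that $S$ fails to separate $u$ and $u'$ with probability $\ll1$.

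Put $C_0=\{u\}$, $C_0'=\{u'\}$ and
$$C_{i+1}=N(C_i)\cap B_{i+1},\quad C'_{i+1}=N(C'_i)\cap B_{i+1},\quad Y_i=C_i\setminus C_i',\quad W_i=C_i\cup C_i'.$$
By induction, the relation $z\in C_i$ between $u$ and $z$ is expressed by a formula with constants from $S$ and four variables. So $u$ and $u'$ are separated if $|C_i|\ne|C_i'|$ for some $i$, or if $S$ meets $N(C_t)\setminus N(C'_t)$.

Let $\tau=\log^{-3/2}q$ and $\eta=q^{-\gamma/2}$. Note that $\gamma\le1/2$. Let $\mathcal A_i$ be the event that for all $l\le i$ we have $|C_l|=|C_l'|$ and
\begin{equation}\label{eq:good}
(1-\tau)^lx_l\le|Y_l|\le|C_l|\le(1+\tau)^lx_l,\qquad e(Y_l,W_l)\le\eta x_l/\beta.
\end{equation}
The event $\mathcal A_0$ always holds, and $(1\pm\tau)^t=1+o(1)$.

Call a path of length two from a vertex of $Y_i$ to another vertex of $W_i$ a \textit{collision}. On $\mathcal A_i$ the number of collisions is at most
\begin{equation}\label{eq:coll}
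\mu|Y_i||W_i|+\beta k\,e(Y_i,W_i)\le(1+o(1))\,kx_i(2x_i/q+\eta).
\end{equation}
The edges from $Y_i$ which do not begin a collision end in distinct vertices of $N(C_i)\setminus N(C_i')$. Hence on $\mathcal A_t$
$$|N(C_t)\setminus N(C_t')|\ge(1-o(1))\,kx_t(1-2x_t/q)\ge v/30,$$
and $S$ misses this set with probability at most $1/q$.

Since $t=O(\log q)$, it remains to prove the following, uniformly in $i<t$: the probability that $\mathcal A_i$ holds but \eqref{eq:good} fails for $l=i+1$ is $\ll1$. Write $B=B_{i+1}$ and $n=qx_{i+1}/x_i$. Then $n\gg1$ and $x_in\gg q$.

\smallskip
\textit{Edges.} Every vertex of $Y_{i+1}$ has a neighbour in $Y_i$, and every vertex of $W_{i+1}$ has one in $W_i$. The matrix $A^3$ has diagonal entries $k\lambda$ and other entries $O(k^2/q)$. So, given any outcome of the first $i$ steps in $\mathcal A_i$,
$$\E\,e(Y_{i+1},W_{i+1})\lesssim\frac{n^2}{v^2}\Bigl(x_ik\lambda+\frac{x_i^2k^2}q\Bigr)\le\frac{x_{i+1}}\beta\Bigl(\frac{\beta^2x_{i+1}}{x_i}+\frac{\beta x_{i+1}}q\Bigr)\lesssim q^{-\gamma}\,\frac{x_{i+1}}\beta.$$
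Markov's inequality gives the second part of \eqref{eq:good}.

\smallskip
\textit{Sizes.} Let $X$ equal $C_i$ on $\mathcal A_i$ and be empty otherwise. We check that $X$ satisfies \eqref{eq:dom} with $x=x_i$. We look back only eight steps, so that the factors $q^{o(1)}$ do not accumulate.

Let $i_0=\max\{0,i-8\}$. For $i_0\le l\le i$ let $\nu_l(z)=\PP(\mathcal A_{i_0},\,z\in C_l)/x_l$. Let $K_l$ have zero diagonal and other entries $\PP(\mathcal A_{i_0},\,z,z'\in C_l)/x_l^2$. Both $\nu_{i_0}$ and $K_{i_0}$ have mass $O(1)$. Since the $B_l$ are uniform and $x_l\ge1$, we have $\nu_{l+1}\lesssim P\nu_l$ and $K_{l+1}\lesssim P(K_l+\diag(\nu_l))P$. Hence
$$K_i\lesssim P^{i-i_0}K_{i_0}P^{i-i_0}+\sum_{l=i_0}^{i-1}P^{i-l}\diag(\nu_l)P^{i-l}.$$
If $i_0=0$, then $K_0=0$ and all $\nu_l\lesssim1/v$, because $u$ is uniformly random. If $i_0>0$, then by Lemma~\ref{lem:est}(ii) the first term and the terms with $l\le i-4$ have entries $\lesssim v^{-2}$, while $\nu_l\lesssim1/v$ for $l\ge i-4$. A term with $\nu_l\lesssim1/v$ is $\lesssim P^{2(i-l)}/v$. Another application of Lemma~\ref{lem:est}(ii) gives \eqref{eq:dom}.

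Apply Lemma~\ref{lem:mix} to $X$ and to its subset $X\cap Y_i$. Outside an event of probability $\ll1$, we have on $\mathcal A_i$
$$\frac{e(C_i,B)}{|C_i|},\ \frac{e(Y_i,B)}{|Y_i|}=\bigl(1+O(\log^{-2}q)\bigr)\frac{x_{i+1}}{x_i}.$$
Let $\zeta$ be the number of collisions whose middle vertex is in $B$. By \eqref{eq:coll}, its conditional expectation on $\mathcal A_i$ is $\lesssim x_{i+1}(x_i/q+\eta)\ll x_{i+1}$. So $\zeta\le x_{i+1}\log^{-2}q$ outside an event of probability $\ll1$. Finally
$$e(Y_i,B)-\zeta\le|Y_{i+1}|\le|C_{i+1}|\le e(C_i,B),$$
which gives the first part of \eqref{eq:good}.
\end{proof}

\begin{lem}\label{lem:most}
There is a set of $O(\log v)$ vertices from which all but $o(v)$ vertices are definable.
\end{lem}

\begin{proof}
If $a$ is bounded, take the union of $\lceil3a/c\rceil$ independent copies of the set $S$ of Proposition~\ref{pr:sep}. With positive probability it separates every $u\in V_0$ from every other vertex.

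Suppose that $a\to\infty$, so that $q=v^{o(1)}$. Let $S'$ be the union of $\lceil7/c\rceil$ independent copies of $S$. We have $\|Q1_{V\setminus V_0}\|^2\le\Lambda^2v/k^2<q\sqrt v$ by Lemma~\ref{lem:py}. So only $O(q\sqrt v)=o(k)$ vertices have more than $k/4$ neighbours outside $V_0$. Delete these from $V_0$ and call the result $V_1$. For $u\in V_1$ and $u'\ne u$, the set
$$V(u,u')=(V_1\cap N(u))\setminus N(u')$$
has at least $k/2$ elements.

Put $y_i=vq^{-i}$ and choose $p$ with $q^2\le y_p<q^3$. By Lemma~\ref{lem:est}(iv) and Chebyshev's inequality, for $i\le p$ the set $Z_i$ misses $V(u,u')$ with probability $O(q/y_i+v^{-1/5})=O(y_i^{-1/5})$.

Choose $40$ independent sequences of $p$ uniformly random vertices, and divide them into an even and an odd group of $20$. The first $i$ terms of a sequence define a copy of $Z_i$. Let $R_i$ be the union of these copies over the group with the parity of $i$. Thus $R_0=V$, and $R_{i-1}$ is independent of $R_i$.

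Consider pairs with $u\in V_1$ and $u'\ne u$. The expected number of such pairs in $R_p$ which are not separated by $S'$ is $O(q^6q^{-7})$. For $1\le i\le p$, the expected number of such pairs in $R_{i-1}$ for which $R_i$ misses $V(u,u')$ is $O(y_{i-1}^2y_i^{-4})=O(1/y_i)$. These expectations have sum $o(1)$, so we can fix an outcome in which there are no pairs of either kind.

Name the vertices of $S'$ and the $40p=O(\log v)$ vertices of the sequences. Then each $R_i$ is definable, and so is each vertex of $R_p\cap V_1$. If the vertices of $R_i\cap V_1$ are definable, then their neighbourhoods separate each $u\in R_{i-1}\cap V_1$ from the rest of $R_{i-1}$, so $u$ is definable. By downward induction all vertices of $V_1$ are definable.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
Take the set given by Lemma~\ref{lem:most}, and let $U$ be the set of vertices not definable from it. Each $u\in U$ fails to be separated from some $u'\ne u$. Every definable neighbour of $u$ is then adjacent to $u'$, so $d(u,U)\ge(1-\beta)k$. By Proposition~\ref{pr:basic}(iv), the average degree in $U$ is at most $k|U|/v+r=o(k)$. So $U$ is empty and $\sigma(G)=O(\log v)$. This contradicts the choice of our sequence.
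\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:cons}]
Imprimitive and graphic graphs are determined by their parameters, with finitely many exceptions~\cite{BV}, and are easy to label canonically. This gives (ii) and (iii) for them.

Otherwise let $S$ split $G$, with $|S|\le C\log v$. An automorphism fixing $S$ pointwise fixes every definable vertex, which gives (i). Quantify existentially over the constants, state that the formulas defining the vertices partition $V$ into singletons, and list the adjacencies between them. This sentence has at most $|S|+4$ variables and determines $G$, so (ii) follows from~\cite{CFI}. For (iii), run the $3$-dimensional algorithm after individualizing each list of at most $C\log v$ vertices. Every list which splits $G$ orders $V$ canonically. Output the lexicographically first adjacency matrix obtained.
\end{proof}

A running time $v^{o(\log v)}$ in Theorem~\ref{th:cons}(iii) would give the same for isomorphism of groups given by multiplication tables, by way of Latin square graphs. We do not know whether the dimension in Theorem~\ref{th:cons}(ii) can be replaced by a constant. Nor do we know whether ordinary colour refinement suffices in Theorem~\ref{th:main}.

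\begin{thebibliography}{99}

\bibitem{Ba1} L. Babai, On the complexity of canonical labeling of strongly regular graphs, SIAM J. Comput. 9 (1980), 212--216.

\bibitem{Ba2} L. Babai, On the automorphism groups of strongly regular graphs II, J. Algebra 421 (2015), 560--578.

\bibitem{Ba3} L. Babai, Graph isomorphism in quasipolynomial time, Proc. 48th STOC (2016).

\bibitem{Ba4} L. Babai, Groups, graphs, algorithms: the graph isomorphism problem, Proc. ICM 2018.

\bibitem{BCSTW} L. Babai, X. Chen, X. Sun, S.-H. Teng, J. Wilmes, Faster canonical forms for strongly regular graphs, Proc. 54th FOCS (2013).

\bibitem{BW1} L. Babai, J. Wilmes, Quasipolynomial-time canonical form for Steiner designs, Proc. 45th STOC (2013).

\bibitem{BW2} L. Babai, J. Wilmes, Asymptotic Delsarte cliques in distance-regular graphs, J. Algebraic Combin. 43 (2016), 771--782.

\bibitem{BV} A. E. Brouwer, H. Van Maldeghem, Strongly Regular Graphs, Cambridge University Press, 2022.

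\bibitem{CFI} J.-Y. Cai, M. F\"urer, N. Immerman, An optimal lower bound on the number of variables for graph identification, Combinatorica 12 (1992), 389--410.

\bibitem{CST} X. Chen, X. Sun, S.-H. Teng, Multi-stage design for quasipolynomial-time isomorphism testing of Steiner 2-systems, Proc. 45th STOC (2013).

\bibitem{He} H. A. Helfgott, Isomorphismes de graphes en temps quasi-polynomial, S\'eminaire Bourbaki, Ast\'erisque 407 (2019).

\bibitem{KLMP} J. H. Koolen, C. Lv, G. Markowsky, J. Park, An improved bound for strongly regular graphs with smallest eigenvalue $-m$, preprint (2025).

\bibitem{Me} K. Metsch, Improvement of Bruck's completion theorem, Des. Codes Cryptogr. 1 (1991), 99--116.

\bibitem{Mi} G. L. Miller, On the $n^{\log n}$ isomorphism technique, Proc. 10th STOC (1978).

\bibitem{Ne} A. Neumaier, Strongly regular graphs with smallest eigenvalue $-m$, Arch. Math. 33 (1979), 392--400.

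\bibitem{Py} L. Pyber, Large connected strongly regular graphs are Hamiltonian, arXiv preprint (2014).

\bibitem{SS} S. Shelah, J. Spencer, Zero-one laws for sparse random graphs, J. Amer. Math. Soc. 1 (1988), 97--115.

\bibitem{Sp} D. A. Spielman, Faster isomorphism testing of strongly regular graphs, Proc. 28th STOC (1996).

\bibitem{SW} X. Sun, J. Wilmes, Structure and automorphisms of primitive coherent configurations, arXiv:1510.02195.

\end{thebibliography}

\end{document}
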